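\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\St}{\mathbb S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Stochastically forced compressible flows\\ above and below the adiabatic exponent $9/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feireisl, Maslowski and Novotn\'y constructed random weak solutions of the barotropic Navier--Stokes system with additive noise for adiabatic exponents $\gamma>3/2$. We treat every $\gamma>1$ except $9/8$, in bounded Lipschitz domains. For $\gamma>9/8$ we obtain solutions for all finite energy data, with the energy inequality from the initial time. For $1<\gamma<9/8$ and spatially smooth data we obtain infinitely many solutions in the energy class, which satisfy the energy equality after a jump at $t=0$. The threshold is sharp for compactness: below it, solutions satisfying the full energy inequality are in general neither unique nor sequentially stable.
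\end{abstract}

\section{Problem formulation}

The density $\vr$ and velocity $u$ of a randomly forced viscous gas in a bounded Lipschitz domain $\Omega\subset\R^3$ obey
\begin{gather*}
d\vr+\Div(\vr u)\,dt=0,\qquad
d(\vr u)+\big(\Div(\vr u\otimes u)+\nabla p(\vr)-\Div\St\big)dt=\vr\,dw,\\
u|_{\partial\Omega}=0,\qquad \vr(0)=\vr_0,\qquad (\vr u)(0)=m_0 .
\end{gather*}
Here $\St=\St(\nabla u)=\nu(\nabla u+\nabla^tu-\frac23\Div u\,\I)+\eta\Div u\,\I$, with $\nu>0$, $\eta\ge0$. Throughout, $p\in C[0,\infty)\cap C^2(0,\infty)$ and
\begin{equation}\label{press}
p(0)=0,\qquad p'>0,\qquad \lim_{z\to\infty}z^{1-\gamma}p'(z)=p_\infty>0,\qquad \gamma>1 .
\end{equation}

Feireisl, Maslowski and Novotn\'y \cite{FMN} solved this problem path by path for $\gamma>3/2$ and then made a measurable selection, in the manner of \cite{BT}. The martingale theory \cite{BH,Sm,BFH} has the same restriction, which comes from the deterministic results \cite{Li,FNP}. For the unforced system the restriction has recently been relaxed. Hong, Peng and Zhu \cite{HPZ} reach $\gamma>4/3$ on the torus, and state an extension to smooth bounded domains. Liu and Zhang \cite{LZ} reach $\gamma>9/8$ on $\R^3$. For smaller $\gamma$ we know of no construction in the energy class for large data without symmetry.

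\subsection{Weak formulation}

Put $v=u-w$, $\Omega_T=(0,T)\times\Omega$ and $P(\vr)=\vr\int_1^\vr p(z)z^{-2}dz$. We write $(\Div\A)_i=\partial_j\A_{ij}$ and $(\nabla u)_{ij}=\partial_ju_i$. The data always satisfy
\begin{equation}\label{data}
\begin{gathered}
0\le\vr_0\in L^\gamma(\Omega),\quad \vr_0\not\equiv0,\quad
E_0=\int_\Omega\Big(\frac{|m_0|^2}{2\vr_0}+P(\vr_0)\Big)<\infty,\\
w\in L^\infty(0,T;W^{1,\infty}_0(\Omega)).
\end{gathered}
\end{equation}
Here $W_0^{1,\infty}$ consists of the Lipschitz fields vanishing on $\partial\Omega$, and $w$ is strongly measurable. A \emph{weak solution} is a pair with
\[
0\le\vr\in C([0,T];L^1)\cap L^\infty(0,T;L^\gamma),\quad u\in L^2(0,T;W^{1,2}_0),\quad \vr|u|^2\in L^\infty(0,T;L^1)
\]
that satisfies 1 and 2 below. We say separately which of the inequalities in 3 hold.

\begin{enumerate}
\item \textsc{Equation of continuity.} For $\varphi\in C_c^\infty([0,T)\times\overline\Omega)$ and every $B\in C^\infty[0,\infty)$ that is affine for large arguments,
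\begin{equation}\label{cont}
\int_{\Omega_T}B(\vr)(\partial_t\varphi+u\cdot\nabla\varphi)+\big(B(\vr)-\vr B'(\vr)\big)\Div u\,\varphi=-\int_\Omega B(\vr_0)\varphi(0).
\end{equation}
\item \textsc{Momentum equation.} With test functions in $C_c^\infty([0,T)\times\Omega)$,
\begin{equation}\label{mom}
\partial_t(\vr v)+\Div(\vr v\otimes u)+\vr(u\cdot\nabla)w+\nabla p(\vr)-\Div\St=0,\quad (\vr v)(0)=m_0 .
\end{equation}
\item \textsc{Energy inequalities.} Let
\[
\cF(\tau)=\int_\Omega\Big(\frac12\vr|v|^2+P(\vr)\Big)(\tau)+\int_0^\tau\!\!\int_\Omega\Big(\St:\nabla v+\big(\vr v\otimes u+p(\vr)\I\big):\nabla w\Big).
\]
The two inequalities are
\begin{align}
\cF(\tau)&\le E_0&&\text{for a.a. }\tau,\tag{E0}\\
\cF(\tau)&\le\cF(s)&&\text{for a.a. }0<s<\tau.\tag{E1}
\end{align}
\end{enumerate}
Relations (\ref{cont}), (\ref{mom}), (E0), (E1) are those of \cite{FMN}, with the terms regrouped.

A function is \emph{tame} if it is bounded and continuous almost everywhere. The data are \emph{smooth} if $\vr_0$ and $u_0=m_0/\vr_0$ lie in $C^\infty(\overline\Omega)$, $\min\vr_0>0$, $u_0|_{\partial\Omega}=0$, and $w$ and all its $x$-derivatives are tame. Smooth data may thus have jumps in time.

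\subsection{Main results}

Theorem \ref{main} provides random weak solutions in two regimes, and Theorem \ref{sharp} separates the regimes.
\begin{itemize}
\item For $\gamma>9/8$ and all data (\ref{data}), there is a solution satisfying (E0). In the periodic case it also satisfies (E1).
\item For $1<\gamma<9/8$ and all smooth data, there are infinitely many solutions satisfying (E1) with equality.
\item For $1<\gamma<9/8$ and $w=0$, some data have infinitely many solutions satisfying both (E0) and (E1). A sequence of them converges strongly to a pair that is not a solution. Hence the stability property on which \cite{FMN} rests is false in this range.
\end{itemize}

These results have limits. The value $\gamma=9/8$ is left open. In the first statement we do not prove (E1) in a bounded domain, because we cannot exclude concentration of energy on $\partial\Omega$. We also ask for strong measurability of the paths, where \cite{FMN} asks for weak measurability. In the second statement (E0) is not obtained. As in \cite{FMN}, the solutions are not claimed to be adapted.

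The exponent $9/8$ is due to Liu and Zhang \cite{LZ}. So are the fractional momentum bound on $\R^3$, its derivation from a projected determinant estimate in the spirit of Serre \cite{Se}, and its use for compactness. Section \ref{s} proves a local version that allows noise and a boundary.

The main new ingredient is the construction below $9/8$ in Section \ref{e}. It is a convex integration with subsolutions in the sense of \cite{DS}. Concentration, temporal correctors and moving concentrated profiles go back to \cite{MS}, \cite{BV} and \cite{BCK}, respectively. The preprint \cite{NU} obtains non-uniqueness for the compressible system from the rest state, a situation in which (E0) must fail. Sections \ref{ps} and \ref{app} treat random data and L\'evy noise.

\section{Weak sequential stability above $9/8$}\label{s}

In this section $\Omega$ may also be the flat torus.

\begin{Proposition}\label{stab}
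Let $\gamma>9/8$ and $p_n(z)=p(z)+\delta_nz^{\gamma+3}$, where $0\le\delta_n\to0$. Let $(\vr_n,u_n)$ be weak solutions with pressure $p_n$ that satisfy (E0). Assume that $w_n$ is bounded in $L^\infty(0,T;W_0^{1,\infty})$ and that, for some data (\ref{data}),
\[
w_n\to w\ \text{in }L^1(0,T;W^{1,\infty}),\quad \vr_{0,n}\to\vr_0\ \text{in }L^\gamma,\quad m_{0,n}\rightharpoonup m_0\ \text{in }L^1,\quad E_{0,n}\to E_0 .
\]
Then, along a subsequence, $\vr_n\to\vr$ in $L^1(\Omega_T)$ and $u_n\rightharpoonup u$ in $L^2(0,T;W_0^{1,2})$. The limit is a weak solution with pressure $p$ that satisfies (E0). On the torus it inherits (E1) as well.
\end{Proposition}

We abbreviate $L^a(0,T;X)$ to $L^aX$, denote weak limits by bars, and pass to subsequences freely. Cut-offs $\zeta\in C_c^\infty(\Omega_T)$ take values in $[0,1]$ and are supported in small balls.

\subsection{Uniform bounds}

From (E0) and the inequalities of Gronwall and Korn,
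\begin{equation}\label{ub}
\esssup_t\int_\Omega\big(\vr_n|u_n|^2+\vr_n^\gamma+p_n(\vr_n)\big)+\|u_n\|_{L^2W^{1,2}}\le C .
\end{equation}
On the torus the mean of $u_n$ is controlled because $\vr_n(t)\ge c$ on a set of measure at least $c$.

Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, $T_1(z)=z$ for $z\le1$, and $T_1(z)=2$ for $z\ge3$. By (\ref{cont}), $T_k(\vr_n)\to\overline{T_k}$ in $C_{\rm weak}([0,T];L^2)$. Hence $T_k(\vr_n)u_n\rightharpoonup\overline{T_k}u$. Since $\|(\vr_n-T_k(\vr_n))u_n\|_{L^1}\le Ck^{(1-\gamma)/2}$, we get
\begin{equation}\label{mconv}
\vr_nu_n\rightharpoonup\vr u\quad\text{weakly-}*\text{ in }L^\infty L^{2\gamma/(\gamma+1)},
\end{equation}
where $\vr$ is the weak limit of $\vr_n$. By convexity, $\vr|u|^2\in L^\infty L^1$.

\subsection{Momentum estimates}

\begin{Lemma}\label{frac}
If $0<\alpha<\frac{8\gamma-9}{8\gamma+2}$, then $\zeta\vr_nv_n$ is bounded in $L^2H^{-1+\alpha}(\R^3)$.
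\end{Lemma}

\begin{proof}
We drop $n$ and set
\[
r=\zeta\vr,\qquad q=\zeta\vr v,\qquad \A=\zeta\big(\vr v\otimes u+(p_n(\vr)+K)\I\big).
\]
Then
\begin{equation}\label{loc}
\partial_tq+\Div\A=\Div(\zeta\St)+f,
\end{equation}
with $q,\A,f$ bounded in $L^2L^1$. Let $b\in\R^3$, $|b|\le1$. The symmetric part of $v\otimes(u-b)$ is at least $\frac12v\otimes v-\frac12|w-b|^2\I$. As $\gamma>1$, a large constant $K$ gives
\begin{equation}\label{pos}
\operatorname{sym}(\A-q\otimes b)\ge c\,(r\,v\otimes v+r^\gamma\I).
\end{equation}

\emph{Choice of $b$.} We use velocity averaging \cite{GLPS}. Let $\St_b(x)=\int(\zeta\St)(t,x+tb)\,dt$. Then $\widehat{\St_b}(\xi)=\widehat{\zeta\St}(-b\cdot\xi,\xi)$, so
\[
\int_{|b|<1}\int|\xi|\,|\widehat{\St_b}|^2\,d\xi\,db\le C\|\zeta\St\|_{L^2}^2 .
\]
Fix $b$ with $\|\St_b\|_{\dot H^{1/2}}\le C$.

\emph{Convex test functions.} Let $\phi\ge0$ be an even Schwartz function of integral one with $\hat\phi$ compactly supported. A subscript $\ell\in(0,1/2)$ denotes convolution in $x$ with $\ell^{-3}\phi(\cdot/\ell)$. Let $\Phi$ be convex on $\R^3$ with $|\nabla\Phi|\le1$. Let $G$ be $\nabla\Phi_\ell$ times a fixed cut-off equal to one near the support of $\St_b$. Convexity gives $\|G\|_\infty+\|\nabla G\|_1+\ell\|\nabla G\|_\infty\le C$. Therefore
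\[
\|G(\cdot+h)-G\|_2^2\le C\min\{1,|h|,|h|^2/\ell\},\qquad \|G\|_{\dot H^{1/2}}^2\le C|\log\ell| .
\]
Test (\ref{loc}) with $\nabla\Phi_\ell(x-tb)$. The viscous term is $\int\St_b:\nabla G$. By (\ref{pos}) and Jensen's inequality,
\begin{equation}\label{vir}
\iint\Big(\frac{q_\ell\otimes q_\ell}{r_\ell}+r_\ell^\gamma\I\Big)(t,x+tb):\nabla^2\Phi(x)\,dx\,dt\le C|\log\ell|^{1/2}.
\end{equation}
Here the nonnegative singular part of $\nabla^2\Phi$ has been discarded.

Put $g(x)=\sup_t|q_\ell(t,x+tb)|^2$ and $Y=\|q_\ell\|_{L^2(\R^4)}<\infty$. Bernstein's inequality and (\ref{loc}) give
\[
\|g\|_1\le2\|q_\ell\|_{L^2L^\infty}\|(\partial_t+b\cdot\nabla)q_\ell\|_{L^2L^1}\le C\ell^{-5/2}Y .
\]
Take for $\nabla\Phi$ the Brenier map from the normalization of $g1_{B_R}$ to the uniform measure on the unit ball. Then $\det\nabla^2\Phi\ge g/\|g\|_1$ a.e.\ in $B_R$, by \cite{Br} and \cite[Theorem 4.4]{Mc}. The first matrix in (\ref{vir}) has determinant at least $r_\ell^{2\gamma-1}|q_\ell|^2$. Use the arithmetic--geometric mean inequality for matrices and let $R\to\infty$:
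\[
Z:=\iint r_\ell^{(2\gamma-1)/3}|q_\ell|^{4/3}\le C|\log\ell|^{1/2}\big(\ell^{-5/2}Y\big)^{1/3}.
\]

\emph{Interpolation.} The function $k=|q_\ell|^2/r_\ell\le(r|v|^2)_\ell$ has $\|k\|_1\le C$ and $\|k\|_\infty\le C\ell^{-3}$. Moreover
\[
|q_\ell|^{2(2\gamma+1)}=\big(r_\ell^{(2\gamma-1)/3}|q_\ell|^{4/3}\big)^3k^{2\gamma-1}.
\]
By H\"older's inequality, $Y^{4\gamma+2}\le Z^3\|k\|_\infty\|k\|_1^{2\gamma-2}$. Thus $Y^{4\gamma+1}\le C|\log\ell|^{3/2}\ell^{-11/2}$. Since $11/(8\gamma+2)<1-\alpha$, summation over dyadic $\ell$ finishes the proof.
\end{proof}

Fix such an $\alpha$. By the Aubin--Lions lemma,
\begin{equation}\label{strong}
\zeta\vr_nv_n\to\zeta\vr v\quad\text{in }L^2H^{-1+\alpha/2}.
\end{equation}
If $a\in L^1\cap H^{-1}$, $\psi\in H^1$ and $a\psi\in L^1$, then $\langle a,\psi\rangle=\int a\psi$, as one sees by truncating and mollifying $\psi$. Consequently $\vr_nv_n\otimes u_n\to\vr v\otimes u$ and $\vr_n|v_n|^2\to\vr|v|^2$ in $\mathcal D'(\Omega_T)$.

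\subsection{Pressure estimates}

Let $\beta$ be bounded, supported in $\operatorname{supp}\zeta$, and satisfy $\partial_t\beta+\Div(\beta u)=g\in L^2$. Put $\theta=\nabla\Delta^{-1}\beta$ and $D_t\theta=\partial_t\theta+(u\cdot\nabla)\theta$. Then
\[
\Div D_t\theta=g-\beta\Div u+\partial_iu_j\partial_j\theta_i,\qquad \curl D_t\theta=\nabla u_j\times\partial_j\theta .
\]
Let $a=6/\alpha$ and $1/s=1/2+1/a$. Elliptic estimates give, locally in space,
\begin{equation}\label{comm}
\|D_t\theta\|_{L^2H^{1-\alpha/2}}\le C\|D_t\theta\|_{L^2W^{1,s}}\le C\big(\|u\|_{L^2W^{1,2}}\|\beta\|_{L^\infty L^a}+\|g\|_{L^2L^s}\big).
\end{equation}
Suppose that (\ref{mom}) holds with some pressure $\Pi\in L^1_{\rm loc}$, and that $\zeta\vr v\in L^2H^{-1+\alpha}$. With $\mu=\frac43\nu+\eta$, the test function $\zeta\theta$ gives
\begin{equation}\label{test}
\iint\zeta(\Pi-\mu\Div u)\beta=-\int\langle\zeta\vr v,D_t\theta\rangle\,dt-\iint H\cdot\theta,
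\end{equation}
where
\[
H=\vr v(\partial_t\zeta+u\cdot\nabla\zeta)+(\Pi-\mu\Div u)\nabla\zeta-\nu\curl u\times\nabla\zeta-\zeta\vr(u\cdot\nabla)w .
\]
To justify this, first mollify $\beta$ in $x$, which makes $\zeta\theta$ admissible. The corresponding sources converge to $g$ in $L^2L^s$ by the commutator lemma of \cite{DL}. The mollification is then removed using (\ref{comm}) and dominated convergence.

Apply (\ref{test}) to $(\vr_n,u_n)$ with $\beta=\zeta T_k((1+\vr_n)^{\gamma/a})$. The right-hand side of (\ref{comm}), $\|\theta\|_\infty$ and $\|H\|_1$ are bounded uniformly in $n$ and $k$. Hence
\begin{equation}\label{pest}
\iint\zeta^2p_n(\vr_n)\vr_n^{\gamma/a}\le C .
\end{equation}
It follows that $\delta_n\vr_n^{\gamma+3}\to0$ and $p(\vr_n)\rightharpoonup\overline p$ in $L^1_{\rm loc}(\Omega_T)$. The limit solves (\ref{mom}) in $\mathcal D'(\Omega_T)$ with pressure $\overline p$.

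\subsection{Pointwise convergence of the densities}

We now follow \cite{Li,FNP}. Compare (\ref{test}) for $\beta_n=\zeta T_k(\vr_n)$ with (\ref{test}) for the limit equation and $\beta=\zeta\overline{T_k}$. On the support of $\zeta$, $\theta_n\to\theta$ uniformly and $H_n\rightharpoonup H$ as measures. Also $D_t\theta_n\rightharpoonup D_t\theta$ in the spaces of (\ref{comm}). By (\ref{strong}) the right-hand sides converge, so
\begin{equation}\label{flux}
\overline{pT_k}-\overline p\,\overline{T_k}=\mu\,d_k\quad\text{a.e.},\qquad d_k:=\overline{T_k\Div u}-\overline{T_k}\Div u .
\end{equation}
In particular $d_k\ge0$.

Let $\Theta_k$ be the weak limit of $|T_k(\vr_n)-T_k(\vr)|^{\gamma+1}$. The function $p_c(z)=c(z-1)_+^\gamma$ is convex, and $p-p_c$ is nondecreasing for small $c>0$. Since $T_k$ is concave, the left-hand side of (\ref{flux}) dominates the weak limit of
\[
\big(p_c(\vr_n)-p_c(\vr)\big)\big(T_k(\vr_n)-T_k(\vr)\big),
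\]
and hence dominates $c'\Theta_k-C$. On the other hand $\iint d_k\le C(\iint\Theta_k)^{1/(\gamma+1)}$. Therefore
\begin{equation}\label{osc}
\sup_k\int_{\Omega_T}\Theta_k<\infty .
\end{equation}

Extend density and velocity by zero outside $\Omega$, and by $(\vr_0,0)$ for $t<0$. Then
\[
\partial_t\overline{T_k}+\Div(\overline{T_k}u)=h_k:=\overline{(T_k-\vr T_k')\Div u}.
\]
By \cite{DL}, $\overline{T_k}\in C([0,T];L^1)$ and this equation can be renormalized. As $\overline{T_k}\to\vr$ in $L^\infty L^1$, we have $\vr\in C([0,T];L^1)$.

Let $B'=0$ on $[K,\infty)$ and $k\ge2K$. On the set $\{\overline{T_k}\le K,\ \vr_n\ge k\}$ we have $k\le T_k(\vr_n)\le2|T_k(\vr_n)-\overline{T_k}|$. The Cauchy--Schwarz inequality and (\ref{osc}) then give $\|B'(\overline{T_k})h_k\|_1\le Ck^{(1-\gamma)/2}$. Letting $k\to\infty$ proves (\ref{cont}) for $(\vr,u)$.

Finally use $L_k(z)=z\int_1^zT_k(y)y^{-2}dy$ in (\ref{cont}). This is allowed after replacing $z$ by $z+\ep$ and letting $\ep\to0$. Since $d_k\ge0$,
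\[
\int_\Omega\big(\overline{L_k}-L_k(\vr)\big)(\tau)\le\int_0^\tau\!\!\int_\Omega\big(T_k(\vr)-\overline{T_k}\big)\Div u .
\]
The difference $T_k(\vr)-\overline{T_k}$ tends to zero in $L^1$, and by (\ref{osc}) also in $L^2$. Thus $\overline{\vr\log\vr}=\vr\log\vr$, which gives $\vr_n\to\vr$ in $L^1(\Omega_T)$ and $\overline p=p(\vr)$. The bound (\ref{ub}) is uniform in time, so (\ref{mom}) holds with its initial condition.

\subsection{Conclusion}

It remains to pass to the limit in $\cF_n$. The tensor $\mathbb M_n=\vr_nv_n\otimes u_n+p_n(\vr_n)\I$ may concentrate on $\partial\Omega$, where $\nabla w$ need not vanish. We show that such a concentration does no work.

Every $\varphi\in W^{1,\infty}_0$ is a limit of test functions whose gradients are uniformly bounded and converge a.e. Hence $\psi(t)\varphi(x)$, with $\psi\in C_c^\infty(0,T)$, is admissible in (\ref{mom}) for each $n$ and for the limit. All terms not containing $\mathbb M_n$ converge, by (\ref{ub}) and (\ref{mconv}). Therefore
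\[
\iint\psi\,\mathbb M_n:\nabla\varphi\to\iint\psi\,\mathbb M:\nabla\varphi,\qquad \mathbb M=\vr v\otimes u+p(\vr)\I .
\]
Sums of such products are dense in $L^1W_0^{1,\infty}$, and $\mathbb M_n$ is bounded in $L^\infty L^1$. So $\int_0^\tau\!\int\mathbb M_n:\nabla w_n\to\int_0^\tau\!\int\mathbb M:\nabla w$ for every $\tau$.

The energy densities are bounded below and converge in $\mathcal D'(\Omega_T)$, and the dissipation is weakly lower semicontinuous. This proves (E0). On the torus the total energies converge in $\mathcal D'(0,T)$, so the inequality $\cF_n'\le0$ also passes to the limit. Proposition \ref{stab} follows.

\section{Existence of solutions for irregular forces}\label{e}

\begin{Proposition}\label{above}
Let $\gamma>9/8$. For all data (\ref{data}) there is a weak solution satisfying (E0). On the torus it also satisfies (E1).
\end{Proposition}

\begin{proof}
Take $\vr_{0,n}=\min\{\vr_0,n\}$, $m_{0,n}=m_0\sqrt{\vr_{0,n}/\vr_0}$ and $\delta_n=n^{-\gamma-4}$. The pressure $p_n$ satisfies (\ref{press}) with an exponent above $3/2$. For such pressures, \cite[Proposition 3.1]{FMN} gives a weak solution with (E0) and (E1) in any bounded Lipschitz domain, for any data (\ref{data}). We use it with $w_n=w$.

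On the torus, take $w_n$ smooth in time with $w_n(0)=0$, and use the classical theory \cite{Li,Fe} with the bounded force $\partial_tw_n$. The identities of \cite[Section 3]{FMN} convert its solutions to the present formulation. In both cases Proposition \ref{stab} applies.
\end{proof}

For the rest of this section, $1<\gamma<9/8$ and $\Omega$ is a bounded Lipschitz domain. A function is \emph{regular} if it and all its $x$-derivatives are bounded and Lipschitz in $t$, with tame time derivatives. A \emph{regular pair} consists of regular $\vr$ and $v$ such that $\inf\vr>0$, $v|_{\partial\Omega}=0$ and $\partial_t\vr+\Div(\vr u)=0$, where $u=v+w$.

\begin{Proposition}\label{below}
Let $w$ be as for smooth data and let $(\bar\vr,\bar v)$ be a regular pair. There is $e_*$ with the following property. For all $e>e_*$ and $\ep>0$ there is a weak solution such that $\cF=e$ a.e.\ in $(0,T)$ and
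\[
\esssup_t\big(\|\vr-\bar\vr\|_{L^\gamma}+\|v-\bar v\|_{W^{1,2}}\big)\le\ep .
\]
Moreover $(\vr,\vr v)\in C([0,T];L^1)$, and it equals $(\bar\vr,\bar\vr\bar v)$ at $t=0$ and $t=T$.
\end{Proposition}

The following count motivates the construction. A ball with mass and radius $L^4$ and speed $L^{-2}$ has kinetic energy and dissipation rate of order one. It crosses a cube of side $L$ in time $L^3$. Holding it together against its own pressure takes a force $L^{8-8\gamma}$. A compressive stress of unit integral on the cube supplies a force $L^{-1}$, which is larger exactly when $\gamma<9/8$. We therefore concentrate a given stress on one small cube at a time. The momentum released in doing so is stored in other, heavier balls.

\subsection{The building block}

\begin{Lemma}\label{block}
There is $c_0=c_0(\gamma)\in(0,1)$ with the following property. Let $G=(0,1)\times(-2,2)^3$, let $\D$ be a positive definite diagonal matrix, and let $\vr_*(y)$ be smooth and positive on $[-2,2]^3$. Then there are sequences, indexed by $N$, of regular $r,q$ with compact support in $G$ and of tame symmetric $\A$ with compact support in $y$, such that
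\begin{equation}\label{B1}
\partial_tr+\Div q=0,\qquad \partial_tq+\Div\A=0 .
\end{equation}
With $z=q/(\vr_*+r)$ and some $K_N\to\infty$, they satisfy
\begin{gather}
\esssup_t\Big(\|r_-\|_\infty+\|r\|_\gamma+\|q\|_1+\|z\|_{W^{1,2}}+\Big|\int\A\,dy\Big|\Big)\to0,\label{B2}\\
\D+\A-q\otimes z\ge K_N\big(|r|+|r|^\gamma+|z|+|\nabla z|\big)\I,\label{B3}\\
\liminf_{N\to\infty}\int_Gq\cdot z\ge c_0|G|\tr\D .\label{B4}
\end{gather}
\end{Lemma}

\begin{proof}
We may assume that $D_1$ is the largest of the entries $D_i$ of $\D$. Let $N$ be large and even, and let $n_0,J$ be fixed integers. Put
\[
\kappa=N^{-n_0},\qquad L_j=(2N)^{-j},\qquad \sigma_j=(N^3/2)^j=16^{-j}L_j^{-3}\qquad(0\le j\le J).
\]
We write $x\la y$ if $x\le CN^{n_1}y$, where $n_1$ is an absolute number and $C$ is independent of $N$. Only finitely many such inequalities occur. We fix $n_0$ so large that $x\la\kappa^{1/4}y$ always implies $x=o(y)$. We then fix $J\ge11n_0/(9-8\gamma)$, so that
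\begin{equation}\label{J}
L_J\le L_J^{9-8\gamma}\le\kappa^{11}.
\end{equation}

\emph{Step 1: cubes and times.} The cube of level $0$ is $(-2,2)^3$. A cube $Q$ of level $j$ has side $4L_j$. Its core $Q^\circ$ is the concentric cube of side $2L_j$. For $j<J$ the core is divided into $N^3$ children of level $j+1$. The parent of $Q$ is denoted by $\hat Q$.

Each $Q$ has a set $I_Q$ of active times, a union of intervals of length $\tau_j$. The union of their middle thirds is $I_Q^\circ$. At level $0$, $I_Q=(0,1)$. Divide each middle third into equal \emph{rounds}: $\kappa^{-7}$ rounds if $j=0$, and one round otherwise. Divide each round into $2N^3$ equal intervals and assign them to the children in the order $1,\dots,N^3,N^3,\dots,1$. Thus
\[
\tau_j=(4/3)^j\kappa^7L_j^3\qquad(j\ge1).
\]
At most one cube of each level is active at any time, and level $j$ is active for a total time $3^{-j}$. Let $0\le\psi_Q\le1$ be supported in $I_Q$ and equal to one on $I_Q^\circ$, given on each interval by a rescaled copy of one fixed smooth bump.

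For $j\ge1$ put $\lambda_Q=1_{I_Q}-N^{-3}1_{I^\circ_{\hat Q}}$. These functions sum to zero over siblings. On each round of $\hat Q$, $\lambda_Q$ has mean zero and is even about the midpoint. Hence $\lambda_Q=\ddot\Lambda_Q$, where $\Lambda_Q\in C^{1,1}$ vanishes outside $I^\circ_{\hat Q}$, $|\dot\Lambda_Q|\la\tau_j$ and $|\Lambda_Q|\la\tau_j^2$.

\emph{Step 2: concentrating the stress.} Let $\Sigma$ be the diagonal tensor with entries
\[
\Sigma_{ii}(y)=D_i\min\{1,(3-2|y_i|)_+\}\prod_{k\ne i}1_{\{|y_k|<1\}} .
\]
Let $\Sigma_Q(y)=\Sigma((y-y_Q)/L_j)$, where $y_Q$ is the centre of $Q$. Then $\D1_{Q^\circ}\le\Sigma_Q\le\D1_Q$. Define
\[
\A^1=\sum_{j=1}^J\sum_{Q\text{ of level }j}\sigma_j\lambda_Q\Sigma_Q,\qquad
\pi=\sum_{j=0}^J\sum_{Q\text{ of level }j}\sigma_j1_{I_Q\times Q^\circ}.
\]
Since $N^{-3}\sigma_{j+1}=\sigma_j/2$, we have
\begin{equation}\label{A1}
\D+\A^1\ge\tfrac12\pi\D,\qquad \int\A^1dy=0 .
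\end{equation}

\emph{Step 3: particles.} Tile each $Q$ of level $j\ge1$ by cells of side $d=LN^{-4}$, where $L=L_j$. Some cells receive a particle $a$, of mass $M$ and position $X(t)$, starting at the centre $y_a$ of the cell. There are two kinds.

An \emph{anchor} is placed in each cell where $\Div\Sigma_Q\ne0$. Such a cell lies in $Q\setminus Q^\circ$. On it $\Div\Sigma_Q$ is a constant $f_a/d^3$, with $|f_a|\le2D_1d^2N^{-4}$. Let $\omega_a$ be $d^{-3}$ times the indicator of the cell, and put
\[
M=\kappa^{10}L^4,\qquad X=y_a-\sigma_j\Lambda_Qf_a/M .
\]
Then $|\dot X|\la\kappa^{-3}L^{-2}$ and $|X-y_a|\la\kappa^4L$. Note that $X-y_a$ is parallel to $\ddot X$.

\emph{Bullets} are placed in the cubes of level $J$. In coordinates centred at $y_Q$, there is one in each cell of $Q^\circ$ with $|y_{a,1}|<L/2$. It moves by
\[
X=\big((1\pm\psi_Q/2)^{1/2}y_{a,1},\ y_{a,2},\ y_{a,3}\big),\qquad \pm=\operatorname{sign}y_{a,2}.
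\]
Thus $|\dot X|\la\kappa^{-7}L^{-2}$, and $|\ddot X|\le C_0L\tau_J^{-2}$ with an absolute constant $C_0$. Let $\omega_a$ be $d^{-3}$ times the indicator of the cell translated to $X(t)$, and put
\[
M=\frac{\sigma_JD_1d^2\tau_J^2}{4C_0N^4L}\la\kappa^{14}L^4 .
\]
Each cube of level $J$ has $4N^{12}$ bullets. Hence, with an absolute $c>0$,
\begin{equation}\label{kin}
\int_0^1\sum_{\rm bullets}M|\dot X|^2dt\ge c\,3^{-J}\sigma_JL_J^3D_1=c\,48^{-J}D_1 .
\end{equation}

Define $\A^2=-e_1\otimes e_1\int_{-\infty}^{y_1}\sum_{\rm bullets}M\ddot X_1\omega_a$. By the symmetry in $y_1$, it is supported in the sets $I_Q\times Q^\circ$ of level $J$. Each row has $N^4$ bullets, so $|\A^2|\le\sigma_JD_1/4$. Altogether,
\begin{equation}\label{A2}
\begin{gathered}
\D+\A^1+\A^2\ge\tfrac14\pi\D,\qquad \Div(\A^1+\A^2)=-\sum_aM\ddot X\omega_a,\\
M|\ddot X|\le D_1\sigma_{j-1}d^2/N .
\end{gathered}
\end{equation}
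A particle of $Q$ moves only during $I^\circ_{\hat Q}$. The number of particles moving at a given time is therefore $\la1$. The total number of particles of level $j$ is $\la L_j^{-3}$.

\emph{Step 4: radii.} Let $\ell_*=\kappa L$ for anchors and $\ell_*=\kappa^8L$ for bullets. Let $Q_0\supset\dots\supset Q_{j-1}$ be the ancestors of $Q$. With $\theta_{-1}=1$ and $\theta_i=\kappa^7L_i^3$ for $i\ge0$, give the particle the radius
\[
\ell(t)=\ell_*\Big(1-\sum_{i=0}^{j-1}(\theta_{i-1}-\theta_i)\psi_{Q_i}(t)\Big).
\]
Let $k=k(a,t)\le j-1$ be the largest index with $t\in I_{Q_k}$. Then $\pi\ge\sigma_k$ on $Q$. Since $\theta_{k-1}\la\tau_k$,
\[
\ell_*\theta_k\le\ell\le\ell_*\theta_{k-1},\qquad |\dot\ell|\la\ell_*,\qquad |\ddot\ell|\la\ell_*/\theta_{k-1}.
\]
While the particle moves, $k=j-1$ and $\ell=\ell_*\theta_{j-1}$. This radius is $\la\kappa^8L^4$ for anchors and $\la\kappa^{15}L^4$ for bullets. With $W=|\dot X|+|\dot\ell|$, and using (\ref{J}), we obtain
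\begin{equation}\label{small}
\begin{gathered}
M\ell_*^{-3}\la\kappa,\qquad \sum_a\big(W^2\ell+MW\big)\la\kappa,\\
\ell^2+W\ell+M|\ddot\ell|\la\kappa\,\sigma_kd^2/N .
\end{gathered}
\end{equation}

Now comes the estimate that needs $\gamma<9/8$. From $\ell\ge\ell_*\kappa^7L_k^3$ and $L_k\ge L$,
\[
M^\gamma\ell^{2-3\gamma}\la\kappa^bL^{2+\gamma}L_k^{6-9\gamma}\le\kappa^bL^{9-8\gamma}\,L^2L_k^{-3}.
\]
Here $b=16-14\gamma>1/4$ for anchors and $b=30-31\gamma>-5$ for bullets. By (\ref{J}), in both cases
\begin{equation}\label{hold}
M^\gamma\ell^{2-3\gamma}\la\kappa^{1/4}\sigma_kd^2/N .
\end{equation}

Let $\chi$ be the standard radial mollifier, proportional to $\exp(-1/(1-|y|^2))$ on the unit ball, and let $\chi_s=s^{-3}\chi(\cdot/s)$. Set
\begin{gather*}
\vr_a=M\chi_\ell(y-X),\qquad V_a=\dot X+\frac{\dot\ell}{\ell}(y-X),\qquad h=\sum_aM\chi_{\ell_*}(y-y_a),\\
r=\sum_a\vr_a-h,\qquad q=\sum_a\vr_aV_a .
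\end{gather*}
Both $r$ and $q$ vanish near $t=0$ and $t=1$. They satisfy $\partial_tr+\Div q=0$, and
\begin{equation}\label{part}
\partial_t(\vr_aV_a)+\Div(\vr_aV_a\otimes V_a)=\vr_a\ddot X+\vr_a\frac{\ddot\ell}{\ell}(y-X).
\end{equation}
For large $N$ the balls $B_\ell(X)$ are pairwise disjoint. Indeed, anchors stay in their own cells, and bullets stay in the cores of level $J$ at mutual distances at least $d/2$. Each such ball meets only those summands of $h$ that have the same $\ell_*$. The larger balls $B_d(X)$ lie in $Q$, and their overlap is bounded independently of $N$.

\emph{Step 5: stresses near a particle.} We need two facts. First, let $g$ be supported in $B_s$, with $|g|\le Fs^{-3}$, $\int g=0$ and $\int y\times g=0$. Then $g=\Div\mathbb E$ for a continuous symmetric $\mathbb E$, linear in $g$ and supported in $\overline B_s$, with $|\mathbb E|\le CFs^{-2}$.

To see this, take $s=1$. Bogovskii's operator \cite{Ga} gives $E\in W_0^{1,4}(B_1)$ with $\Div E=g$. The antisymmetric part of $E$ has mean zero. So $E_{ij}-E_{ji}=\partial_lC_{ijl}$, with $C_{ijl}=-C_{jil}\in W_0^{2,4}(B_1)$. Now take $\mathbb E_{ij}=E_{ij}-\frac12\partial_l(C_{ijl}-C_{ilj}-C_{jli})$.

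Second, for $s\le d$ the tensor
\[
\mathbb Z_s=s^{-2}1_{B_s}\I+\frac{y\otimes y}{|y|^4}1_{B_d\setminus B_s}-d^{-2}1_{B_d}\I
\]
is divergence free, because its normal components match on both spheres.

Centre these objects at $X$, and consider the force
\[
g_a=M\ddot X\big(\omega_a-\chi_\ell(y-X)\big)-\vr_a\frac{\ddot\ell}{\ell}(y-X).
\]
Join $\ell$ to $d$ by a geometric progression $s_i$ of ratio at most $2$, with a fixed number $O(\log N)$ of terms. Then $g_a$ is the sum of its radial term, the term $M\ddot X(\omega_a-\chi_d)$, and the terms $M\ddot X(\chi_{s_{i+1}}-\chi_{s_i})$. Each has zero resultant and zero torque; for anchors this uses $X-y_a\parallel\ddot X$. By (\ref{A2}) and (\ref{small}), the first fact applies to each term, with some $s\le d$ and $F=C\sigma_kd^2/N$.

Add $CF\mathbb Z_s$ to each resulting $\mathbb E$, sum over the terms, and add $N^{-1}\sigma_kd^2\mathbb Z_\ell$. This gives a tame symmetric $\A_a$ with
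\[
\Div\A_a=g_a,\qquad \A_a\ge\frac{\sigma_kd^2}{N\ell^2}1_{B_\ell(X)}\I-C\frac{\log N}{N}\,\pi\,1_{B_d(X)}\I .
\]
Define $\A=\A^1+\A^2+\sum_a(\A_a+\vr_aV_a\otimes V_a)$. Then (\ref{B1}) follows from (\ref{A2}) and (\ref{part}). For large $N$,
\begin{equation}\label{low}
\D+\A-\sum_a\vr_aV_a\otimes V_a\ge\frac18\pi\D+\sum_a\frac{\sigma_kd^2}{N\ell^2}1_{B_\ell(X)}\I .
\end{equation}

\emph{Step 6: verification.} By (\ref{small}), $r_-\le h\to0$ uniformly. Outside the balls $B_\ell(X)$ we have $z=0$ and $r=-h$, and $\pi\ge1$ on the support of $h$. In the ball of particle $a$,
\[
z=\frac{\vr_a}{\vr_a+\vr_*-h}V_a,\qquad 0\le\vr_aV_a\otimes V_a-q\otimes z\le CW^2\I .
\]
Since $\chi^{1/n}$ is smooth for every $n$, we have $|\nabla\vr_a|\le C_n\ell^{-1}(M\ell^{-3})^{1/n}\vr_a^{1-1/n}$. Choose $n$, depending on $n_0$ and $J$, so that $(M\ell^{-3})^{1/n}\le N$. Also $|\nabla h|\le C/\ell$ in the ball. Hence $|z|+|\nabla z|\la W/\ell$ there.

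Now (\ref{B3}) follows from (\ref{small}), (\ref{hold}) and (\ref{low}). Relation (\ref{small}) also gives the assertions of (\ref{B2}) on $q$ and $z$, and $\sum_aW^2\ell^3\to0$. With (\ref{kin}), the last limit proves (\ref{B4}), with $c_0$ depending only on $J$.

By (\ref{B1}), for a constant $c_\chi$,
\[
\int\A\,dy=\frac12\frac{d^2}{dt^2}\int r\,y\otimes y\,dy=\frac12\frac{d^2}{dt^2}\sum_aM\big(X\otimes X+c_\chi\ell^2\I\big).
\]
The radii contribute $\la\sum_aM\ell_*^2\la\kappa$. For the bullets, $\sum MX\otimes X$ is constant in time, by the symmetry in $y_1$ and the opposite signs $\pm$. For the anchors, $\sum M(|\dot X|^2+|\ddot X||X-y_a|)\la\kappa^4$, while $\sum M\ddot X\otimes y_a=\int\A^1dy=0$ by (\ref{A1}). Thus $\int\A\,dy\to0$ uniformly in $t$. Integrating the trace of (\ref{B3}) in $y$ now gives $\|r\|_\gamma\to0$ uniformly.
\end{proof}

By translation, spatial rotation and simultaneous dilation of $t$ and $y$, the lemma holds on every box of the same shape whose spatial axes are eigenvectors of $\D$.

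\subsection{Subsolutions}

A \emph{subsolution of level $e$} is a regular pair together with a tame symmetric tensor $\cR\ge c\,\I$, $c>0$, satisfying two conditions. First, (\ref{mom}) holds with $\Div\cR$ added on the left. Second, for a.a.\ $\tau$,
\begin{equation}\label{level}
\cF(\tau)+\frac12\int_\Omega\tr\cR(\tau)+\int_0^\tau\!\!\int_\Omega\cR:\nabla w=e .
\end{equation}
Adding $c(t)\I$ to $\cR$ preserves the equation and raises the left-hand side of (\ref{level}) by $\frac32|\Omega|c(\tau)$. We write $\|\cR\|=\int_{\Omega_T}\tr\cR$.

For a tame vector field $f$, extended by zero outside $\Omega$, let $\mathcal Kf$ be the diagonal tensor with entries
\[
\int_{-\infty}^{x_i}(f_i)_+\,dx_i+\int_{x_i}^\infty(f_i)_-\,dx_i .
\]
It is tame, and
\[
\mathcal Kf\ge0,\qquad \Div\mathcal Kf=f,\qquad \|\mathcal Kf\|_{L^1(\Omega)}\le C\|f\|_{L^1(\Omega)} .
\]

\begin{Lemma}\label{step}
Let $(\vr,v,\cR)$ be a subsolution of level $e$ and let $\ep>0$. There is a subsolution $(\vr',v',\cR')$ of level $e+\ep$, with $(\vr',v')=(\vr,v)$ near $t=0$ and $t=T$, such that
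\begin{gather*}
\esssup_t\big(\|\vr'-\vr\|_\gamma+\|\vr'v'-\vr v\|_1+\|v'-v\|_{W^{1,2}}\big)\le\ep,\\
\|\cR'\|\le(1-c_0/8)\|\cR\|+(3T+1)\ep,\\
\|\vr'v'\otimes v'-\vr v\otimes v\|_{L^1(\Omega_T)}\le\|\cR\|+\ep .
\end{gather*}
\end{Lemma}

\begin{proof}
Constants may depend on the given subsolution. Let $(t_0,x_0)\in\Omega_T$ be a continuity point of $\cR$. Let $Y$ be the flow of $u$ with $Y(t_0,y)=y$, and put $\mathcal Y(t,y)=(t,Y)$, $F=\nabla Y$, $\mathcal J=\det F$. Define the push-forward of a tensor by $(\mathcal Y_\#\mathbb B)\circ\mathcal Y=F\mathbb BF^t/\mathcal J$.

Take $\D=\frac12\cR(t_0,x_0)$ and a box $G$ of size at most $\delta$, centred at $(t_0,x_0)$ and aligned with $\D$. On $G$ we have $|F-\I|+|\nabla^2Y|\le C\delta$. If $G$ is small enough, then $\mathcal Y_\#\D\le\cR\le3\D$ on $\mathcal Y(G)$. The sets $\mathcal Y(\overline G)$ have bounded eccentricity. By Vitali's theorem, for small $\delta$ there are finitely many disjoint ones in $\Omega_T$ with
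\[
\sum|G|\tr\D\ge\|\cR\|/7 .
\]

In each box apply Lemma \ref{block} with $\vr_*=\vr(t_0,\cdot)$. Set
\[
\vr'\circ\mathcal Y=(\vr_*+r)/\mathcal J,\qquad v'\circ\mathcal Y=v\circ\mathcal Y+Fz,\qquad \mathbb B=\A-q\otimes z,
\]
and leave the pair unchanged elsewhere. The result is a regular pair.

Let $\mathcal I=\vr(\partial_tv+u\cdot\nabla v+u\cdot\nabla w)$ be the sum of the first three terms of (\ref{mom}), and let $\mathcal I'$ be the same expression for the new pair. In the variables $(t,y)$ the new material derivative is $\partial_t+z\cdot\nabla_y$. Since $\dot F=(\nabla u)F$,
\begin{align*}
\mathcal J(\mathcal I'-\mathcal I)&=r\,\mathcal I/\vr+2\dot Fq+\nabla^2Y:(q\otimes z)+F\big(\partial_tq+\Div(q\otimes z)\big),\\
\mathcal J\Div\mathcal Y_\#\mathbb B&=F\Div\mathbb B+\nabla^2Y:\mathbb B .
\end{align*}
By (\ref{B1}), $\mathcal I'-\mathcal I+\Div\mathcal Y_\#\mathbb B=f$, where $\mathcal Jf=r\,\mathcal I/\vr+2\dot Fq+\nabla^2Y:\A$. Summing over the boxes, we find that the momentum equation holds with
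\[
\cR''=\cR+\sum\mathcal Y_\#\mathbb B-\big(p(\vr')-p(\vr)\big)\I+\St(\nabla v'-\nabla v)+\mathcal K(-f).
\]
The pressure and viscous increments are bounded by $C(|r|+|r|^\gamma+|z|+|\nabla z|)$. So (\ref{B3}) and $\cR\ge\mathcal Y_\#\D$ give $\cR''\ge0$ for large $N$.

Since $\D+\A\ge0$, (\ref{B2}) gives $\sum\int|\A|\,dy\le C+o(1)$, uniformly in $t$. Hence $\|f\|_{L^\infty L^1}\le C\delta+o(1)$. Up to errors of this size in $L^\infty L^1$,
\begin{equation}\label{inc}
\vr'v'\otimes v'-\vr v\otimes v=\sum\mathcal Y_\#(q\otimes z),\qquad \cR''-\cR=\sum\mathcal Y_\#(\A-q\otimes z).
\end{equation}
Let $\Xi$ be $\I$ or $\nabla w$. On each time slice of a box, $F^t\Xi F$ oscillates by $O(\delta)$. So (\ref{B2}) gives
\[
\sum\Big|\int_\Omega\mathcal Y_\#\A:\Xi\Big|\le C\delta+o(1)\quad\text{uniformly in }t .
\]
The remaining terms of (\ref{level}) change by $o(1)$, again by (\ref{B2}).

Choose $\delta$ small and then $N$ large. The left-hand side of (\ref{level}) for $(\vr',v',\cR'')$ is then within $\ep/2$ of $e$. Put $\cR'=\cR''+c(t)\I$, with $c$ chosen to make the level $e+\ep$. The function $c$ is tame and bounded below by a positive constant, and it adds at most $3T\ep$ to $\|\cR''\|$. The stated bounds follow from (\ref{B2}), (\ref{B4}), (\ref{inc}) and $\cR''\ge0$.
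\end{proof}

\begin{proof}[Proof of Proposition \ref{below}]
Apply $\mathcal K$ to minus the residual of $(\bar\vr,\bar v)$ in (\ref{mom}), and add a suitable $c(t)\I$. This gives subsolutions of every level above some $e_*$.

We may assume $\ep<e-e_*$. Start at level $e-\ep$ and apply Lemma \ref{step} with $2^{-k}\ep$, $k=1,2,\dots$. The resulting subsolutions satisfy $\sum_k\|\cR_k\|<\infty$. Therefore $\vr_k$, $\vr_kv_k$, $v_k$ and $\vr_kv_k\otimes v_k$ are Cauchy sequences in
\[
C([0,T];L^\gamma),\qquad C([0,T];L^1),\qquad L^\infty W_0^{1,2},\qquad L^1(\Omega_T),
\]
respectively. Their limits are identified by a.e.\ convergence. Regular pairs satisfy (\ref{cont}), so we can pass to the limit in (\ref{cont}), (\ref{mom}) and (\ref{level}). This gives $\cF=e$ a.e., and in particular $\vr|u|^2\in L^\infty L^1$.
\end{proof}

\subsection{Loss of uniqueness and stability}

\begin{Theorem}\label{sharp}
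Let $1<\gamma<9/8$, let $\Omega$ be a bounded Lipschitz domain, and let $w=0$. There are data (\ref{data}) admitting infinitely many weak solutions that satisfy both (E0) and (E1). A sequence of these converges in $C([0,T];L^\gamma)\times L^2(0,T;W_0^{1,2})$ to a pair that violates (\ref{mom}).
\end{Theorem}

\begin{proof}
On $(0,T)$ take $\bar v=t\varphi(x)$ with $0\ne\varphi\in C_c^\infty(\Omega)$, and let $\bar\vr$ solve the continuity equation with $\bar\vr(0)=1$. This pair violates (\ref{mom}) for small $t$, since its residual at $t=0$ is $\varphi$. Proposition \ref{below} gives solutions of one fixed level $e$ that converge to it. All of them start from the state $(1,0)$.

On $(-T/2,0)$ apply the proposition once to the pair $(1,0)$, with level at least $e+1$ and total dissipation at most $1$. Follow this solution by each of the preceding ones. Density and momentum are continuous at $t=0$, so we obtain weak solutions. For each of them $\cF$ is a.e.\ constant on either side of $0$ and does not increase across $0$.

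Choose $s_0\in(-T/2,0)$ outside the exceptional null set, restrict to $(s_0,s_0+T)$, and shift time. The solutions have the same initial data and satisfy (E0) and (E1). Their limit is not a solution, so infinitely many of them are distinct.
\end{proof}

\section{Problems driven by stochastic forces}\label{ps}

We regard data and solutions as points of the Polish spaces
\[
\mathcal X=L^1\times L^1\times L^1(0,T;W^{1,1}),\qquad \mathcal Z=C([0,T];L^1)\times L^2(0,T;W^{1,2}_0).
\]
The norms and energies in the definition of a weak solution are Borel functions on $\mathcal X\times\mathcal Z$, possibly infinite. Where they are finite, (\ref{cont}), (\ref{mom}), (E0), (E1) and the constancy of $\cF$ each amount to countably many relations between Borel functions. Hence every combination of these conditions defines a Borel set $\mathcal S\subset\mathcal X\times\mathcal Z$.

By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke}, such a set contains the graph of a universally measurable map defined on its projection to $\mathcal X$. Suppose that random data lie in this projection almost surely. Composing them with the map, and modifying on a null set, gives a $\mathcal Z$-valued random variable.

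For $\gamma>9/8$ the required solutions exist by Proposition \ref{above}. For $\gamma<9/8$ and smooth data, apply Proposition \ref{below} with $\bar v=u_0+t\varphi$, $\varphi\in C_c^\infty(\Omega)$, and $\bar\vr$ transported from $\vr_0$ by $\bar v+w$. Since $\varphi$ is arbitrary, for each integer $i$ we may add to $\mathcal S$ the Borel condition $\|u\|_{L^2W^{1,2}}>i$. This proves our main theorem.

\begin{Theorem}\label{main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $p$ satisfy (\ref{press}). Let $(\vr_0,m_0,w)$ be an $\mathcal X$-valued random variable, on any probability space, that satisfies (\ref{data}) almost surely.
\begin{enumerate}
\item[(i)] If $\gamma>9/8$, there is a $\mathcal Z$-valued random variable $(\vr,u)$ on the same space that is almost surely a weak solution satisfying (E0). The same holds on the torus, with both (E0) and (E1).
\item[(ii)] If $1<\gamma<9/8$ and the data are almost surely smooth, there are infinitely many $\mathcal Z$-valued random variables on the same space that are almost surely weak solutions satisfying (E1) with equality.
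\end{enumerate}
\end{Theorem}

\section{Applications}\label{app}

Let $w$ be a L\'evy process in $W^{k,s}\cap W_0^{1,1}(\Omega;\R^3)$, with $1<s<\infty$ and $k>1+3/s$. This is the class considered in \cite{FMN}. Its c\`adl\`ag paths are bounded and strongly measurable in $W_0^{1,\infty}$, so Theorem \ref{main}(i) applies. In particular, white noise and random kicks are admissible for $\gamma=7/5$ and $\gamma=4/3$.

Part (ii) applies, for instance, to $w=\sum_{i=1}^n\beta_i(t)g_i(x)$. Here $(\beta_i)$ is any L\'evy process in $\R^n$, and the fields $g_i\in C^\infty(\overline\Omega;\R^3)$ vanish on $\partial\Omega$.

\end{document}
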